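\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbb A}\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}
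\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Stable varieties for arbitrary algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Alexeev's compactification of $A_g$ parametrizes projective varieties with an action of a semiabelian variety and an ample divisor that contains no orbit \cite{Al02}. In \cite{AB04a}, Alexeev and Brion asked for a non-commutative counterpart. Given an algebraic group $G$, one wants a class of $G$-varieties containing the equivariant compactifications of $G$ and their degenerations, and a complete moduli space for that class. They solved this problem for connected reductive groups in characteristic zero \cite{AB04a,AB04b}, and later treated spherical varieties \cite{AB06}. These works rest on classification: limits are written down from convex functions, by means of highest weights or of the uniformization of degenerating abelian varieties.

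Here we construct complete moduli for \emph{every} connected algebraic group, in every characteristic. The group may even vary, in a smooth group scheme whose fibers change type. We show that one-parameter families have unique stable limits, that the stable pairs of given numerical type form a proper stack, and that its coarse moduli space is projective. We assume neither a dense orbit, nor seminormality, nor a linearization. In particular, all projective equivariant compactifications of $G$ occur.

The method is to attach to each point $x$ the divisor of those $g\in G$ that move $x$ into the given divisor. The stable model is characterized by the flatness of this family of divisors on $G$, together with ampleness. The extension of the group action is a formal consequence.

For the product of a reductive group and a degenerating abelian variety, in characteristic zero, we also prove that limits of spherical varieties have finitely many orbits and semi log canonical singularities. This puts the compactification of $A_g$ and the theory of stable reductive varieties in a common setting. The assertion on singularities fails already for the additive group. We do not give a toroidal description of the moduli spaces, and we represent the moduli functor on reduced schemes only; on all schemes it need not be algebraic (Example \ref{formal}).

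The closest earlier work, apart from the above, is that of Alexeev and Knutson on branchvarieties \cite{AK10}, which is the case of the trivial group. Projectivity of the moduli of equidimensional branchvarieties is due to Halpern-Leistner, Fernandez Herrero, Jones and Ramkumar \cite{HFJR}. For a linear group and a linearized sheaf, limits can be deduced from \cite{AK10} by mapping to the projectivization of a module; no such map exists in general. Koll\'ar \cite{Ko25} extends actions of smooth group schemes to minimal models, by a different method. Our use of translates of a divisor goes back to Raynaud \cite{Ra70}, and our proof of projectivity adapts Koll\'ar's ampleness lemma \cite{Ko90}.

\section{Main definitions and results}

\begin{notation} (on schemes).
We fix an excellent Noetherian scheme $S$, for example the spectrum of a field or of $\bZ$. Bases of families are Noetherian $S$-schemes, and products are taken over the base under consideration. The letter $k$ denotes an algebraically closed field.
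\end{notation}

\begin{notation} (on groups).
Let $G\to S$ be a smooth group scheme with connected fibers which admits an immersion into a projective space over $S$, and let $e$ be its unit. Any smooth connected algebraic group over a field is an example. We fix an integer $r\geq0$, put
$$
U=\bP^r\times G,
$$
and fix an immersion $U\subseteq\bP^N_S$. We identify $G$ with $(1:0:\cdots:0)\times G$. The \emph{degree} of a divisor in a geometric fiber of $U$ or of $G$ is the degree of its closure, as a cycle in $\bP^N$.
\end{notation}

\begin{definition}\label{stable}
A \emph{stable pair} over a geometric point $\Spec k\to S$ consists of a projective $k$-scheme $X$ with a $G_k$-action, and of a datum $D=(L;s_0,\dots,s_r)$ of an invertible sheaf and $r+1$ sections, such that:
\begin{enumerate}
\item (on singularities) $X$ is reduced and equidimensional,
\item (on positivity) $L$ is ample,
\item (on orbits) the common zero locus of the $s_i$ contains no orbit.
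\end{enumerate}
The pair has \emph{type} $(h,d)$ if $\chi(X,L^j)=h(j)$ for all $j$, and if for every $x\in X(k)$ the divisor
$$
E_x=\{(c,g)\in U_k~\vert~ c_0s_0(gx)+\cdots+c_rs_r(gx)=0\}
$$
has degree at most $d$. We write $n=\dim X=\deg h$.
\end{definition}

For $r=0$, the datum $D$ is an ample Cartier divisor containing no orbit, as in \cite{Al02,AB04b}. At the other extreme, if $r\geq n$, then every reduced projective $G$-scheme of pure dimension $n$ underlies a stable pair. The bound $d$ plays the role of the moment polytope; without it, $\bG_m$ could act on $\bP^1$ with any weight.

\begin{definition}
A \emph{family of stable pairs} over $T$ is a flat proper $T$-scheme $X$, with an action of $G_T$ and a datum $D$ as above, whose geometric fibers are stable pairs. An \emph{isomorphism} of families is an equivariant isomorphism, together with an isomorphism of the invertible sheaves that matches the sections.
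\end{definition}

The first main result (Theorem \ref{limit}) is stable reduction.

\medskip\noindent
{\bf Theorem.}
\emph{Let $S=\Spec R$, where $R$ is a complete discrete valuation ring with algebraically closed residue field. Any family of stable pairs over the generic point extends to $S$ after a finite extension of $R$, and the extension is unique.}
\medskip

The second (Theorems \ref{stack} and \ref{projective}) provides the moduli space.

\medskip\noindent
{\bf Theorem.}
\emph{For any type $(h,d)$ there is a reduced algebraic stack $\cM_{h,d}$, proper over $S$ with finite diagonal, whose points with values in any reduced scheme are the families of stable pairs of that type. Its coarse moduli space is a projective $S$-scheme.}
\medskip

The third (Theorem \ref{slc}) concerns the case where $S$ is a smooth curve in characteristic zero and $G=H\times\cA$, with $H$ connected reductive and $\cA$ a semiabelian scheme. Let $B$ be a Borel subgroup of $H$.

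\medskip\noindent
{\bf Theorem.}
\emph{If the geometric generic fiber of a family of stable pairs is normal and has a dense orbit of $B\times\cA$, then every closed fiber is Cohen--Macaulay and has finitely many orbits. With a suitable boundary, it is semi log canonical with trivial log canonical class.}

\section{General criteria}

\subsection{Free systems}

We first rephrase the condition on orbits as a flatness condition.

\begin{definition}
A \emph{free system} on a scheme $X$ is an effective Cartier divisor $E\subset U\times X$ that contains no fiber of the projection to $X$. For a point $u$ of $U$, we denote by $L_u$ and $s_u$ the restrictions to $u\times X$ of $\cO(E)$ and of its canonical section.
\end{definition}

Since $U$ is smooth with integral geometric fibers, free systems are flat over $X$ and can be pulled back under any morphism.

Consider an action $a:G\times X\to X$ and a datum $D$. Condition (3) of Definition \ref{stable} says that the zero scheme $E$ of $\sum c_i\,a^*s_i$ is a free system; we call it the \emph{incidence system}. It satisfies $L_{(c,g)}\simeq g^*L$ and
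\begin{equation}\label{equiv}
(1\times a)^*E=(\mu\times1)^*E \quad\text{on } U\times G\times X,
\end{equation}
where $\mu((c,g),g')=(c,gg')$. In other words, $E_{gx}=E_xg^{-1}$. Moreover, $E$ determines $D$: the restriction of $\cO(E)$ to $\bP^r\times e\times X$ is $\cO(1)\boxtimes L$, with section $\sum c_is_i$.

\begin{lemma}\label{free}
Let $E$ be a free system on a projective $k$-scheme $X$.
\begin{enumerate}
\item The sheaves $L_u$, $u\in U(k)$, are nef and algebraically equivalent.
\item If they are numerically trivial and $X$ is connected, then $\Supp E_x$ is independent of $x\in X(k)$.
\item If they are ample, then the map $x\mapsto\Supp E_x$ has finite fibers.
\item If $q\geq\max(1,h^1(\cO_X))$, then every $L_u^{2q}$ is globally generated.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $U_k$ is connected and the $s_u$ have no common zero.

(2) On each irreducible component, a section of a numerically trivial sheaf vanishes at all points or at none. By connectedness, the same holds on $X$.

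(3) Otherwise there is an irreducible closed subvariety $C$ of positive dimension, in which the points $x$ with a given support $F$ are dense. The map $E\vert_{U\times C}\to C$ is open, so its source is supported in $F\times C$. For $u\notin F$, the section $s_u$ has no zero on $C$, contradicting ampleness.

(4) Define $\varphi:U_k\to\Pic^0(X)$ by $u'\mapsto L_{u'}\otimes L_u^{-1}$. The closures $Q_j$ of the sets of sums of $j$ values of $\varphi$ form an increasing sequence of irreducible varieties of dimension at most $q$. The sequence is constant as soon as two consecutive terms agree. So $Q_q$ is a closed submonoid, hence a subgroup. Given $x$, the sums of $q$ values of $\varphi$ on $U_k-E_x$ fill a dense open subset of $Q_q$, which meets its negative. Thus there are $u_1,\dots,u_{2q}\notin E_x$ with $\bigotimes L_{u_i}\simeq L_u^{2q}$, and $\prod s_{u_i}$ does not vanish at $x$.
\end{proof}

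\begin{lemma}\label{degree}
If $F$ is an effective Cartier divisor in $U_T$ or $G_T$, flat over $T$, then $t\mapsto\deg F_t$ is lower semicontinuous.
\end{lemma}

\begin{proof}
The function is constructible, so we may assume that $T$ is the spectrum of a discrete valuation ring. The closure of $F$ in $\bP^N_T$ is then flat, and contains $F$ as an open subscheme.
\end{proof}

\subsection{Extension of divisors and of morphisms}

From now until the end of Section \ref{sec:limits}, $S=\Spec R$, where $R$ is a complete discrete valuation ring with uniformizer $\varpi$, residue field $k$ and fraction field $K$. The subscript $0$ denotes special fibers. An $R$-scheme is \emph{good} if it is flat, separated and of finite type, with reduced special fiber. We will use the following elementary fact: if $\varpi$ is a non-zero divisor in a ring $A$ and $A/\varpi A$ is reduced, then $A$ is integrally closed in $A[1/\varpi]$.

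The next lemma is a version of the Ramanujam--Samuel theorem (\cite{EGA4} 21.14) that does not require normality.

\begin{lemma}\label{cartier}
Let $\cY$ be good, let $E$ be a free system on $\cY_K$, and let $\cE$ be its schematic closure in $U\times\cY$. If $\cE$ contains no fiber of the projection to $\cY$, then it is a free system.
\end{lemma}

\begin{proof}
It suffices to show that $\cE$ is a Cartier divisor at each closed point $(u,y)$ of $\cE_0$. Choose $f$ in its ideal at that point, not vanishing identically on $U_0\times y$. For suitable formal coordinates $z_1,\dots,z_b,z$ on $U$, the completed local ring of $U\times\cY$ is $A[[z]]$, where $A=\widehat\cO_{\cY,y}[[z_1,\dots,z_b]]$, and $f$ has non-zero image in $k[[z]]$. By Weierstrass preparation we may assume that $f$ is a distinguished polynomial. The ring $A/\varpi A$ is reduced, so $A$ is integrally closed in $A'=A[1/\varpi]$. In particular, $\Spec A'$ is connected.

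The pull-back $\widehat E$ of $E$ to $\Spec A[[z]][1/\varpi]$ is a Cartier divisor whose local equations divide $f$. Since $A[[z]]/(f)$ is free over $A$, the element $f$ is a non-zero divisor on every fiber over $\Spec A'$. The same then holds for the local equations of $\widehat E$, which is therefore flat over $A'$. So $\widehat E$ is a finite locally free subscheme of $\Spec A'[z]/(f)$. It is thus defined by a monic polynomial $f_1\in A'[z]$ dividing $f$.

The coefficients of $f_1$ and $f/f_1$ are integral over $A$, hence lie in $A$. Therefore $f_1$ is distinguished, and $A[[z]]/(f_1)$ has no $\varpi$-torsion. As schematic closure commutes with flat base change, $f_1$ generates the completed ideal of $\cE$.
\end{proof}

\begin{definition}
Let $(X,D)$ be a family of stable pairs over $K$, with incidence system $E$. An \emph{ample model} is a good projective $R$-scheme $\cX$ with generic fiber $X$, such that $E$ extends to a free system $\cE$ whose sheaves $\cL_u$, $u\in U(R)$, are ample.
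\end{definition}

\begin{lemma}\label{mapping}
Let $\cX$ be an ample model, $\cY$ a good scheme, and $f:\cY_K\to X$ a morphism. If $(1\times f)^*E$ extends to a free system on $\cY$, then $f$ extends to a morphism $\cY\to\cX$.
\end{lemma}

\begin{proof}
Let $\Gamma\subseteq\cY\times\cX$ be the closure of the graph of $f$. The systems on $\cY$ and $\cX$ pull back to two divisors on $U\times\Gamma$. These are flat over $R$ with the same generic fiber, hence equal. So for $y\in\cY(k)$, the divisor $\cE_x$ is the same for all $x\in\Gamma_y$. By Lemma \ref{free} (3), $\Gamma_y$ is finite. Thus the proper morphism $\Gamma\to\cY$ is finite. It is an isomorphism because $\cY$ is integrally closed in $\cY_K$.
\end{proof}

\section{One-parameter degenerations}\label{sec:limits}

\subsection{A moving lemma}

On a normal variety, the theorem of the square gives $g^*L\otimes(g^{-1})^*L\simeq L^2$. This fails on reduced varieties. We need a substitute in which the reductions of the group elements are under control.

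\begin{lemma}\label{moving}
Let $Q$ be a smooth connected commutative algebraic group over $\bar K$, let $\varphi:G_{\bar K}\to Q$ be a morphism of varieties with $\varphi(e)=0$, and let $\Omega\subseteq G_0$ be open and dense. After a finite extension of $R$, there exist $\ell\geq1$ and $g_1,\dots,g_\ell\in G(R)$, with reductions in $\Omega$, such that $\sum\varphi(g_i)=0$.
\end{lemma}

\begin{proof}
We may assume that $\Omega=\Omega^{-1}$. By Chevalley's theorem, $Q$ has a smooth connected unipotent subgroup $Q_u$ with semiabelian quotient. Any morphism from a connected algebraic group to a semiabelian variety that preserves the units is a homomorphism (\cite{Br17} \S5.4). Hence $\psi(g)=\varphi(g)+\varphi(g^{-1})$ takes values in $Q_u$, and it suffices to prove the assertion for $\psi$. If $K$ has characteristic $p>0$, then a power of $p$ kills $Q_u$, and we are done.

Otherwise $Q_u$ is a vector group, and we may assume that $\psi$ is defined over $K$. Let $F\subseteq\cO(G_K)$ be the span of its coordinates; we may assume that $F\neq0$. The order of vanishing along $G_0$ defines a norm on $F$. Since $K$ is complete, $F\cap\cO(G)$ is a lattice. Let $f_1,\dots,f_b$ be a basis. These functions vanish at $e$ and are linearly independent on both fibers of $G$. Put $f=(f_1,\dots,f_b)$ and
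$$
\Sigma:G^b\to\bA^b_R,\quad (g_1,\dots,g_b)\mapsto f(g_1)+\cdots+f(g_b).
$$
On a fiber of characteristic zero, no non-trivial constant linear combination of the $df_i$ vanishes identically. So $\Sigma$ is smooth at a general point of that fiber. Let $I\subseteq R^b$ be the image under $\Sigma$ of the set of $R$-points reducing into $\Omega^b$. We must show that some non-empty sum of elements of $I$ is zero.

If $k$ has characteristic zero, Hensel's lemma shows that $I$ contains all lifts of a dense open subset of $k^b$. Then $I$ meets $-I$.

If $k$ has characteristic $p$, note that the $R$-points reducing into $\Omega^b$ are Zariski dense in $G_K^b$. By the implicit function theorem, $I$ contains a coset $v+\varpi^aR^b$. Choose $j$ with $p^jv\in\varpi^aR^b$. Then $(1-p^j)v\in I$, and adding $p^j-1$ copies of $v$ gives zero.
\end{proof}

\subsection{Construction of the limit}

\begin{proposition}\label{model}
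Any family $(X,D)$ of stable pairs over $K$ has an ample model after a finite extension of $R$.
\end{proposition}

\begin{proof}
We may assume that $X$ is geometrically connected. Choose a flat projective model $\cY$ of $X$. By the flattening theorem (\cite{RG71} 5.2.2), after blowing up a subscheme of $\cY_0$, the closure of $E$ in $U\times\cY$ is flat over $\cY$. It then contains no fiber. By the reduced fiber theorem (\cite{BLR95}; see also \cite{AK10} Theorem 2.5), after a finite extension of $R$ there is a good model finite over $\cY$. We replace $\cY$ by this model. Lemma \ref{cartier} shows that $E$ extends to a free system $\cE_\cY$. Let $\cL_u$ be its sheaves, and put $\cL=\cL_e$, an extension of $L$.

We claim that $\cL$ is semiample. Let $y\in\cY(k)$. Apply Lemma \ref{moving} to
$$
\varphi:G_{\bar K}\to\Pic^0(X_{\bar K})_{\rm red},\quad g\mapsto g^*L\otimes L^{-1},
$$
and to the image in $G_0$ of $U_0-(\cE_\cY)_y$. Over a finite extension of $R$, we obtain sections $u_1,\dots,u_\ell$ of $U$ such that $s_{u_i}(y)\neq0$, and such that
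$$
\cN=\cL_{u_1}\otimes\cdots\otimes\cL_{u_\ell}\otimes\cL^{-\ell}
$$
is trivial on the generic fiber. A multiple of a trivialization is a section of $\cN$ which is non-zero on $\cY_0$. But $\cY_0$ is reduced and connected, and $\cN$ is numerically trivial on it. So this section vanishes nowhere, and $\cN$ is trivial. Thus $\prod s_{u_i}$ is a section of $\cL^\ell$ not vanishing at $y$. By flat base change, such a section exists over $R$ itself. The claim follows by quasi-compactness.

Let $\cX=\Proj\bigoplus_jH^0(\cY,\cL^j)$, with the natural morphism $\rho:\cY\to\cX$. Then $\cX_K=X$ and $\rho_*\cO_\cY=\cO_\cX$. It follows that $\cO_{\cX_0}$ injects into $\rho_*\cO_{\cY_0}$, so that $\cX$ is good. The fibers of $\rho$ are connected, and $\cL$ is numerically trivial on them. By Lemma \ref{free} (2), the image of $\cE_\cY$ in $U\times\cX$ contains no fiber over $\cX$. This image is the closure of $E$, which is therefore a free system by Lemma \ref{cartier}. It pulls back to $\cE_\cY$. By the projection formula, a power of its sheaf at $e$ is some $\cO_\cX(j)$ with $j>0$. So $\cX$ is an ample model.
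\end{proof}

\begin{theorem}\label{limit}
Any family of stable pairs over $K$ extends to a family over $R$, after a finite extension of $R$. Any isomorphism between the generic fibers of two families over $R$ extends uniquely. If the generic fiber has type $(h,d)$, then so does the special fiber.
\end{theorem}

\begin{proof}
Let $(\cX,\cE)$ be an ample model. The scheme $G\times\cX$ is good, and $(\mu\times1)^*\cE$ is a free system on it. By \eqref{equiv} and Lemma \ref{mapping}, the action extends to a morphism $a:G\times\cX\to\cX$. By flatness, this is an action, and \eqref{equiv} holds for $\cE$.

Write the restriction of $\cO(\cE)$ to $\bP^r\times e\times\cX$ as $\cO(1)\boxtimes\cL$, and its canonical section as $\sum c_is_i$. This extends $D$, with $\cL$ ample. Restricting \eqref{equiv} to $\bP^r\times e\times G\times\cX$ shows that $\cE$ is the zero scheme of $\sum c_i\,a^*s_i$. So the condition on orbits holds. The special fiber is reduced, and it is equidimensional because $X$ is. This proves existence.

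Any family over $R$ is an ample model of its generic fiber. By Lemma \ref{mapping}, an isomorphism of generic fibers extends, as does its inverse. The extension matches the actions and the incidence systems, hence also the data $D$. The last assertion follows from flatness and from Lemma \ref{degree}, applied to $\cE\to\cX$.
\end{proof}

By uniqueness, this limit agrees with those of \cite{Al02} and \cite{AB04b} whenever both are defined.

\section{Boundedness}

\subsection{Polarized varieties}

A class of polarized schemes, subschemes or sheaves is \emph{bounded} if its members occur among the geometric fibers of a family of finite type. We use the following standard facts \cite{Gr61,Kl71}:
\begin{enumerate}
\item Polarized schemes $(X,L)$ with finitely many Hilbert polynomials, and with a fixed power of $L$ very ample, are bounded. Boundedness is preserved if $L$ is replaced by numerically equivalent sheaves.
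\item Reduced equidimensional subschemes of bounded degree in a projective space are bounded, as are their normalizations. The irreducible components of members of a bounded class are bounded.
\item Subsheaves with fixed Hilbert polynomial in a bounded class of sheaves are bounded.
\end{enumerate}

The first lemma is in the spirit of \cite{KM83}. The use of Frobenius in its proof follows \cite{Ke08}.

\begin{lemma}\label{normal}
Let $f:Y\to\bP^n_k$ be finite and surjective, where $Y$ is normal and irreducible and $n\geq1$. Put $H=f^*\cO(1)$ and $\beta=(K_Y+(n+1)H)\cdot H^{n-1}$. Then $\beta\geq0$, and $H^{\beta+1}$ defines a morphism which is birational onto its image.
\end{lemma}

\begin{proof}
There is a generically surjective map $\cF\to\omega_Y$, with $\cF$ coherent and $H^i(\cF\otimes H^j)=0$ for all $i,j>0$. In characteristic zero, take the direct image of the canonical sheaf of a resolution and use Grauert--Riemenschneider vanishing. In positive characteristic, take the direct image of $\omega_Y$ under a high power of Frobenius, with the trace map, and use Serre vanishing.

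The sheaf $(f_*\cF)(n+1)$ is $0$-regular, hence globally generated. So the ratios $\xi_i=\omega_i/\omega_1$ of a basis $(\omega_i)$ of $H^0(\omega_Y\otimes H^{n+1})$ span $k(Y)$ over $k(\bP^n)$. Let $Z$ be the divisor of $\omega_1$. Then $f_*Z$ is the divisor of a form $\Phi$ of degree $\beta$. Since an integral element divides its norm, $Z\leq f^*f_*Z$. Hence the $\Phi\xi_i$ are sections of $H^\beta$. The ratios of their products with linear forms generate $k(Y)$.
\end{proof}

\begin{lemma}\label{induction}
Consider a class of polarized schemes $(X,L)$ with fixed Hilbert polynomial $h$, where $L$ is one of the sheaves of a free system on $X$. Assume that there are finite morphisms $\nu:Y\to X$, with $\cO_X\to\nu_*\cO_Y$ injective, such that the $(Y,\nu^*L)$ are bounded. Then the $(X,L)$ are bounded.
\end{lemma}

\begin{proof}
We argue by induction on $n=\deg h$, and first bound $h^1(\cO_X)$. This number is zero if $n=0$. If $n>0$, choose $u$ such that $s_u$ vanishes at no associated point of $\nu_*\cO_Y$ or of $\nu_*\cO_Y/\cO_X$. Let $X'$ be its zero scheme. Then $\cO_{X'}$ injects into $\nu_*\cO_{\nu^{-1}(X')}$, and the free system restricts to $X'$. So the $(X',L_u)$ are bounded, by induction.

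Thus there is a uniform $m>0$ with $H^i(X',L_u^j)=0$ for $i>0$ and $j\geq m$. The exact sequences
$$
0\to L_u^{j-1}\to L_u^j\to L_u^j\vert_{X'}\to0
$$
and Serre vanishing give $H^i(X,L_u^m)=0$ for $i\geq2$. Therefore
$$
h^1(X,L_u^m)\leq h^0(Y,\nu^*L_u^m)-h(m).
$$
The same sequences give $h^1(\cO_X)\leq h^1(X,L_u^m)+\sum_{j=1}^m h^0(X',L_u^j)$, which is bounded.

By Lemma \ref{free} (4), $L^{2q}$ is globally generated for a uniform $q$. Choose a finite morphism $f:X\to\bP^n$ with $f^*\cO(1)=L^{2q}$. The sheaves $(f\nu)_*\cO_Y$ are bounded, hence so are their subsheaves $f_*\cO_X$. So $(f_*\cO_X)(j)$ is globally generated for a uniform $j\geq0$, and then $f^*\cO(j+1)$ is very ample.
\end{proof}

\begin{proposition}\label{bounded}
The polarized varieties $(X,L)$ underlying stable pairs with Hilbert polynomial $h$ are bounded.
\end{proposition}

\begin{proof}
We may assume that $n\geq1$. Let $\nu:Y\to X$ be the normalization, with components $Y_i$, and put $H=\nu^*L^2$. The map $g\mapsto\nu^*(g^*L\otimes L^{-1})\vert_{Y_i}$ takes values in the abelian variety $\Pic^0(Y_i)_{\rm red}$, so it is a homomorphism. Hence the products $s_{(c,g)}s_{(c',g^{-1})}$ are sections of $H$, and they have no common zero. Thus Lemma \ref{normal} applies to each $(Y_i,H)$, and yields integers $\beta_i\geq0$.

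The polynomial $\chi(Y,H^j)-h(2j)$ has degree less than $n$, and is non-negative for large $j$. The coefficient of $j^{n-1}$ in $\chi(Y,H^j)$ is $-K_Y\cdot H^{n-1}/(2(n-1)!)$. So $H^n$ is fixed and $\sum\beta_i$ is bounded above. By Lemma \ref{normal}, the $Y_i$ are normalizations of varieties of bounded degree; their number is at most $H^n$. Now apply Lemma \ref{induction}.
\end{proof}

\subsection{Actions}

\begin{lemma}\label{actions}
Let $P$ be of finite type over $S$, and let $X\to P$ be flat and projective, with a datum $D$ whose sheaf is relatively ample. There exist a reduced $P$-scheme $T$ of finite type and a $G$-action on $X_T$, whose geometric fibers include all actions that make a geometric fiber of $(X,D)$ a stable pair of type $(h,d)$.
\end{lemma}

\begin{proof}
Consider such an action on a fiber $X_k$, and put $\gamma=\dim U_k$. The closure of the cycle $E$ in $\bP^N\times X_k$ has only two bidegrees that can be non-zero. Its degree against $\cO(1)^{\gamma-1}L^n$ is at most $d\,(L^n)$, and its degree against $\cO(1)^\gamma L^{n-1}$ is at most $\deg(U_k)(L^n)$. So the sets $\Supp E$ are bounded. By Chevalley's constructibility theorem, the sets
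$$
\Sigma=\{(g,x,y)~\vert~\Supp E_y=(\Supp E_x)g^{-1}\}\subseteq G_k\times X_k\times X_k
$$
are then fibers of one constructible family.

By Lemma \ref{free} (3), $\Sigma$ has finite fibers over $G_k\times X_k$. By \eqref{equiv}, it contains the graph of the action. This graph is therefore a union of irreducible components of the closure of $\Sigma$. So the graphs, which are reduced, lie in a family of closed subschemes of finite type. The parameters for which the subscheme is the graph of an action form a constructible set. Over a suitable stratification of that set, the family itself is the graph of an action, by spreading out.
\end{proof}

\section{Moduli}

\subsection{Parametrizing actions}

As $G$ need not be proper, its actions are not parametrized by a Hilbert scheme. We use instead the values of an action at finitely many points, and its jets at $e$.

Recall Weil's extension lemma (\cite{SGA3} XVIII 2.3). Consider a morphism $\varphi$ to a group scheme, defined on an open subset of $G_T$ meeting every fiber. If $\varphi(gg')=\varphi(g)\varphi(g')$ wherever this makes sense, then $\varphi$ extends uniquely to a homomorphism.

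\begin{proposition}\label{hom}
Let $P$ be of finite type over $S$ and let $X\to P$ be flat and projective. Let $T$ be a reduced $P$-scheme of finite type, with a $G$-action on $X_T$. After replacing $P$ by a smooth cover, there is a reduced separated $P$-scheme $Z$ of finite type, with a $G$-action on $X_Z$, such that:
\begin{enumerate}
\item Every geometric fiber of the action over $T$ occurs over $Z$.
\item For any reduced $P$-scheme $T'$, an action on $X_{T'}$ whose geometric fibers all occur over $Z$ is induced by a unique $P$-morphism $T'\to Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $P$ is affine. The action is a homomorphism $\varphi:G_T\to\Aut(X/P)$. It takes values in the open and closed subscheme $A$ of automorphisms whose graph has the Hilbert polynomial of the diagonal. This subscheme is quasi-projective; fix an immersion $A\subseteq\bP^M_P$. Over each generic point of $T$, write $\varphi$ as a rational map $(p_0:\cdots:p_M)$, where the $p_j$ are sections of some $\cO_G(a)$. Let $\delta$ bound the degrees of the divisors of all non-zero $p_j$.

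Consider the set of points of $G^\ell$ whose $\ell$ coordinates lie on a divisor of degree at most $\delta$ in their geometric fiber. It is constructible, since such divisors are bounded, and it is stable under specialization by Lemma \ref{degree}. For large $\ell$ it contains no fiber of $G^\ell$, by a dimension count. Its complement is thus a smooth cover of $S$. So we may assume that there are $g_1,\dots,g_\ell\in G(P)$ which, in every geometric fiber, lie on no common divisor of degree at most $\delta$. We may also trivialize the sheaves $g_i^*\cO(1)$.

We first enlarge $T$. The $\varphi(g_i)$ define a morphism $T\to A^\ell$. For each irreducible component of $T$, choose a normal birational model, proper over $A^\ell$, on which the rational map to projective space with coordinates $(p_j(g_i))_{i,j}$ is a morphism. Let $\bar T$ be the disjoint union of these models. We claim that $\varphi$ extends to $G_{\bar T}$.

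Working locally on $\bar T$, rescale the $p_j$ by a common rational function, so that the $p_j(g_i)$ are regular and generate the unit ideal. Suppose that $p_j$ has a pole of order $b>0$ along the fiber over a point of codimension one of $\bar T$, with uniformizer $\varpi$. Then $\varpi^bp_j$ has non-zero restriction to that fiber. The divisor of this restriction contains all the $g_i$, and has degree at most $\delta$ by Lemma \ref{degree}. This is impossible. Since $G_{\bar T}$ is normal, all the $p_j$ are regular.

At any point of $\bar T$, some $p_j(g_i)$ is non-zero. Near the corresponding point of the section $g_i$, the $p_j$ define a morphism to the closure of $A$. Along $g_i$, it agrees with the $i$th projection $\bar T\to A$. So $\varphi$ is a morphism to $A$ on an open subset meeting every fiber, and the claim follows from Weil's lemma.

Next we contract $\bar T$. Let $J_b$ be the scheme of pointed morphisms from the $b$th infinitesimal neighborhood of $e$ to $(A,{\rm id})$. It is affine over $P$, and so is $J=\varprojlim J_b$. Let $Z$ be the schematic image of $\bar T\to A^\ell\times J$. Its structure sheaf is a subalgebra of the direct image of $\cO_{\bar T}$ on $A^\ell$, which is coherent. Hence $Z$ is reduced and finite over $A^\ell$, and the induced map $q:\bar T\to Z$ is proper and surjective.

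We show that $\varphi$ descends to $G_Z$. Let $z\in Z$, and let $A'\subseteq A$ be an affine open neighborhood of the identity at $z$. By properness of $q$, there is a neighborhood $\Omega$ of $e(z)$ in $G_Z$ whose preimage in $G_{\bar T}$ maps into $A'$. By flat base change, a function on $A'$ pulls back to a section of $\cO_\Omega\otimes_{\cO_Z}q_*\cO_{\bar T}$. The jets of $\varphi$ are defined over $Z$. So the image of this section in the coherent sheaf
$$
\cO_\Omega\otimes_{\cO_Z}(q_*\cO_{\bar T}/\cO_Z)
$$
vanishes modulo every power of the ideal of $e$. By Krull's intersection theorem, it vanishes near $e(z)$. Applying this to finitely many generators of $\cO(A')$, we see that $\varphi$ descends to a neighborhood of the unit section. It descends to $G_Z$ by Weil's lemma.

The values and jets of any action over $T'$ define a morphism $T'\to A^\ell\times J$. For $T'=T$, it maps the generic points, hence all points, into the closed subscheme $Z$. Under the assumption of (2), it also has image in $Z$. In both cases it factors through $Z$, since $T'$ is reduced. The given action and the one pulled back from $Z$ have the same jets at $e$. So they agree on geometric fibers, and hence over $T'$. This proves (1) and the existence in (2). Uniqueness holds because $Z$ is embedded in $A^\ell\times J$ by the values and jets of its action.
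\end{proof}

\subsection{The moduli stack}

\begin{theorem}\label{stack}
There is a reduced algebraic stack $\cM=\cM_{h,d}$ with a family of stable pairs of type $(h,d)$, which identifies $\cM(T)$ with the groupoid of such families for every reduced scheme $T$. It is proper over $S$, with finite diagonal.
\end{theorem}

\begin{proof}
Flat proper schemes with a relatively ample invertible sheaf and $r+1$ sections form an algebraic stack, locally of finite type over $S$, with affine diagonal. Having reduced equidimensional geometric fibers is an open condition (\cite{EGA4} 12.2), as is having Hilbert polynomial $h$. By Proposition \ref{bounded}, there is an open substack $\cP$ of finite type on which these conditions hold, and which contains all stable pairs with polynomial $h$.

Let $P\to\cP$ be a smooth cover of finite type. After refining it, Lemma \ref{actions} and Proposition \ref{hom} yield a scheme $Z\to P$. The condition on orbits is open on $Z$: the points of $X_Z$ whose orbit lies in the base locus form a closed subset, and $X_Z\to Z$ is proper. On this open subset, the condition $\deg E_x\leq d$ for all $x$ is closed, by Lemma \ref{degree} and the openness of $X_Z\to Z$. Let $Z_P$ be the resulting reduced subscheme. On reduced $P$-schemes, it represents the actions that give a family of stable pairs of type $(h,d)$.

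This property characterizes $Z_P$ and is preserved by smooth base change. So $Z_P$ and its action descend to a reduced stack $\cM$, which is representable, separated and of finite type over $\cP$, and has the required points. Its diagonal is affine.

The valuative criteria for separatedness and properness may be tested on complete discrete valuation rings with algebraically closed residue field (\cite{LMB} Chapter 7). So they hold by Theorem \ref{limit}. The diagonal, being affine and proper, is finite.
\end{proof}

\subsection{Projectivity}

By \cite{KeM97}, $\cM$ has a coarse moduli space $M$, a proper algebraic space over $S$. Let $\pi:(X,D)\to\cM$ be the universal family, and put
$$
\lambda=\bigotimes_{i=0}^{n+1}(\det R\pi_*L^i)^{(-1)^{n+1-i}\binom{n+1}{i}}.
$$
If a smooth projective curve $C$ maps to a geometric fiber $\cM_k$, then $\deg_C\lambda=L^{n+1}\cdot X_C$ by Riemann--Roch.

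\begin{lemma}\label{nef}
In this situation, $\deg_C\lambda\geq0$. If $L'$ is an invertible sheaf on $X_C$, numerically equivalent to $L^j$ with $j\geq0$, then every invertible subsheaf of $\pi_*L'$ has degree at most $j\deg_C\lambda$.
\end{lemma}

\begin{proof}
The incidence system is a free system on the total space $X_C$. So $L$ is nef on $X_C$ by Lemma \ref{free} (1), which gives the first assertion.

An invertible subsheaf $F\subseteq\pi_*L'$ gives a non-zero section of $L'\otimes\pi^*F^{-1}$. Since $X_C$ is reduced, this section is non-zero on some irreducible component $X'$. For $c\in C$ we obtain
$$
0\leq(jL-\pi^*F)\cdot L^n\cdot X'=j\,(L^{n+1}\cdot X')-(\deg F)(L^n\cdot X'_c).
$$
It remains to note that $L^n\cdot X'_c\geq1$ and $L^{n+1}\cdot X'\leq L^{n+1}\cdot X_C$.
\end{proof}

By Proposition \ref{bounded}, we may choose $m>0$ such that $L^m$ is very ample and has no higher cohomology, on all fibers of $\pi$.

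\begin{theorem}\label{projective}
A positive power of
$$
\Lambda=\lambda^{mh(m)+1}\otimes(\det\pi_*L^m)^{-1}
$$
descends to an $S$-ample sheaf on $M$. In particular, $M$ is a projective $S$-scheme.
\end{theorem}

\begin{proof}
A power of $\Lambda$ descends, since $\cM$ has finite inertia. Relative ampleness can be checked on geometric fibers, so we assume that $S=\Spec k$. We use the Nakai--Moishezon criterion for algebraic spaces (\cite{Ko90} 3.11), and the existence of a finite cover of $\cM$ by a scheme (\cite{EHKV} 2.7). By these, it suffices to show that $\Lambda$ is nef and big on any normal irreducible projective variety $T$ with a generically finite morphism to $\cM$. We work over $T$ from now on.

Put $\cV=\pi_*L^m$, of rank $\rho=h(m)$, and $\cW=\cV^*\otimes\lambda^m$. By Lemma \ref{nef}, $\lambda$ and $\cW$ are nef. Hence so is $\Lambda=\det\cW\otimes\lambda$.

The isomorphisms between the polarized varieties $(X_t,L^m)$ form a scheme of finite type over $T\times T$, and commuting with a given $g\in G(k)$ is a closed condition on it. So there are $g_1=e,g_2,\dots,g_\ell\in G(k)$ such that any such isomorphism commuting with the $g_i$ is equivariant. Embed $X$ into $\bP(\cV)^\ell$ by $x\mapsto(g_ix)$. For large $j$, put $L'=\bigotimes g_i^*L^{mj}$. Then $\pi_*L'$ is locally free and commutes with base change, the map $\cV^{\otimes j\ell}\to\pi_*L'$ is surjective, and its kernel cuts out the embedded variety in each fiber. Dualizing and twisting, we obtain
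$$
0\to\cN\to\cW^{\otimes j\ell}\to\cQ\to0,\qquad \cN=(\pi_*L')^*\otimes\lambda^{mj\ell}.
$$
Here $\cN$ is nef by Lemma \ref{nef}. Next, the monomials of degree $m$ in $s_0,\dots,s_r$, say $b$ in number, form a nowhere vanishing section of $\cV^{\oplus b}$. This gives a surjection $\cW^{\oplus b}\to\lambda^m$. We claim that $\cB=\det\cQ\otimes\lambda^m$ is big.

Let $p:\bP\to T$ be the bundle of lines in $\cW^{\oplus\rho}$. It carries a tautological map $\cO(-1)^{\oplus\rho}\to p^*\cW$. The open subset $\bP^\circ$ where this map is invertible parametrizes bases of the $\cV_t$, up to a scalar. The two surjections above define a morphism
$$
\kappa:\bP^\circ\to{\rm Gr}\times\bP^{b\rho-1},
$$
where ${\rm Gr}$ is a Grassmannian. Its Pl\"ucker--Segre coordinates extend to sections of $p^*\cB\otimes\cO(c)$ on $\bP$, where $c=j\ell\,{\rm rank}(\cQ)+1$.

Suppose that two points of $\bP^\circ$, over $t$ and $t'$, have the same image. The first component of $\kappa$ shows that the two bases define an isomorphism $(X_t,L^m)\simeq(X_{t'},L^m)$ commuting with the $g_i$. It is thus equivariant. By the second component, it matches the $m$th multiples of the incidence systems. So it matches these systems over the smooth locus of $X_t$, and then everywhere, by flatness. It is therefore an isomorphism of stable pairs, and it determines one basis from the other, up to a scalar. As $T\to\cM$ is generically finite and $\cM$ has finite diagonal, $\kappa$ is generically finite. Hence $p^*\cB\otimes\cO(c)$ is big.

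Let $H$ be ample on $T$. By Kodaira's lemma, $p^*(\cB^a\otimes H^{-1})\otimes\cO(ac)$ has a non-zero section for some $a>0$. This is a non-zero map
$$
\Gamma^{ac}(\cW^{\oplus\rho})=(p_*\cO(ac))^*\to\cB^a\otimes H^{-1}.
$$
Divided powers of nef vector bundles are nef, in any characteristic (\cite{Ko90} \S3). So on a blowing up of $T$, the class of $\cB^a\otimes H^{-1}$ is the sum of a nef and an effective class. This proves the claim.

Finally, $\cB\otimes\det\cN$ is big, and equals $(\det\cW)^{a'}\otimes\lambda^m$ for some $a'>0$. Since $\det\cW$ and $\lambda$ are nef, $\Lambda$ is big.
\end{proof}

\section{Reductive and semiabelian groups}

In this section, except in the final examples, $k$ has characteristic zero and $S$ is a smooth curve over $k$, with a closed point $0$ and function field $K$. We take $G=H\times\cA$, where $H$ is a connected reductive group with Borel subgroup $B$, and $\cA\to S$ is a semiabelian scheme. A normal irreducible variety with an action of a geometric fiber $H\times A$ is called \emph{spherical} if $B\times A$ has a dense orbit in it.

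\subsection{Orbits}

\begin{lemma}\label{spherical}
A projective spherical $H\times A$-variety $Z$ is Cohen--Macaulay, and has finitely many $B\times A$-orbits. At a general point of any invariant prime divisor $F$, the Lie algebra of $H\times A$ generates $T_Z(-\log F)$.
\end{lemma}

\begin{proof}
Let $G'$ be the quotient of $H\times A$ that acts faithfully. Its largest connected affine subgroup $G'_{\rm aff}$ is reductive. By \cite{Br10} Theorem 2, there is an equivariant morphism $Z\to G'/G''$, where $G''$ contains $G'_{\rm aff}$ with finite index. The group $A$ acts transitively on the base. The components of a fiber are normal, with a dense orbit of a Borel subgroup of $G'_{\rm aff}$. So we are reduced to spherical varieties under a reductive group, for which the assertions are well known (\cite{Ti11} \S\S15, 25, 29).
\end{proof}

\begin{lemma}\label{dense}
Let $Y$ be a normal irreducible $G$-scheme, flat and projective over $S$, with spherical geometric generic fiber. Then $B\times\cA_0$ has a dense orbit in each irreducible component $Z$ of $Y_0$.
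\end{lemma}

\begin{proof}
Write $B=B_u\rtimes T$, and let $\cS=T\times\cA$, a semiabelian scheme. The field $F=k(Y)^{B_u}$ is the function field of a homogeneous space under $\cS_K$. If $N_K$ is the kernel of this action, then $\trdeg_KF=\dim\cS_K/N_K$.

Let $v$ be the valuation of $F$ defined by $Z$. Its residue field is $\bar F=k(Z)^{B_u}$, by the following standard argument. Embed $Y$ into the projectivization of an $H$-module. Any element of $\bar F$ is a quotient of $B_u$-invariants of the same degree in the homogeneous coordinate ring of $Z$. These lift to $B_u$-invariant forms, by complete reducibility. It follows that $\trdeg_k\bar F\leq\trdeg_KF$.

Let $N_0$ be the kernel of the action of $\cS_0$ on a model of $\bar F$. A faithful action of a semiabelian variety has finite general stabilizers, so general orbits have dimension $\dim\cS_0/N_0$. It now suffices to show that $\dim N_0\leq\dim N_K$. Indeed, this gives $\bar F^{\cS_0}=k$, and Rosenlicht's theorem applies.

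Let $g\in N_0$ have finite order $\ell$, prime to the multiplicity of $Z$ in $Y_0$. After an \'etale base change, $g$ lifts to an $\ell$-torsion section $\tilde g$ of $\cS$. Then $\tilde g$ acts on the valuation ring of $v$, trivially on the residue field, and fixes a uniformizer of $S$ at $0$. So it acts on $\mathfrak m_v/\mathfrak m_v^2$ by a root of unity whose order divides both $\ell$ and the multiplicity, that is, trivially. Having finite order, $\tilde g$ then acts trivially on $F$. Thus $g$ lies in the closure of $N_K$. Such points $g$ are dense in the identity component of $N_0$, which proves the inequality.
\end{proof}

\subsection{Singularities}

The next result was obtained by classification in \cite{Al02} for semiabelian groups, and in \cite{AB04b} for reductive varieties. Our proof uses logarithmic vector fields, as in \cite{Br07}.

\begin{theorem}\label{slc}
Let $(X,D)\to S$ be a family of stable pairs with spherical geometric generic fiber. Then $X_0$ is Cohen--Macaulay, and has finitely many $B\times\cA_0$-orbits.

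Let $\Theta$ be the divisor of a general linear combination of the $s_i$. After shrinking $S$ around $0$, there is an effective divisor $\Delta$ on $X$ such that $K_X+\Delta\sim0$ and $(X_0,(\Delta+\epsilon\Theta)\vert_{X_0})$ is semi log canonical for $0<\epsilon\ll1$. So this pair is stable in the sense of the log Minimal Model Program.
\end{theorem}

\begin{proof}
The assertion on orbits follows from Lemma \ref{dense} applied to $X$, and Lemma \ref{spherical} applied to the normalizations of the components of $X_0$.

Shrink $S$ so that the other fibers are spherical, the Lie algebra $\fg$ of $G$ is free, and there is an \'etale coordinate $z$ vanishing only at $0$. Let $X^\circ$ be the union of the open orbits in the fibers over $S-\{0\}$. On $X^\circ$, the surjection of $\wedge^n\fg$ onto the determinant of the relative tangent bundle defines an equivariant morphism $\tau:X^\circ\to\bP(\wedge^n\fg)$.

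Choose a projective resolution $\sigma:Y\to X$, an isomorphism over $X^\circ$, such that $\tau$ extends to $Y$ and $\partial Y=Y-X^\circ$ is a divisor with simple normal crossings. The action lifts to $Y$ if we resolve the closure of the graph of $\tau$ by a procedure that commutes with smooth morphisms (\cite{Ko07} Chapter 3). We may assume that each component of $\partial Y$ lies in $Y_0$ or dominates $S$.

Each $\xi\in\wedge^n\fg$ defines a section $\xi\wedge z\partial_z$ of $\cO(-K_Y-\partial Y)$. These sections have no common zero on $X^\circ$. They do not all vanish on a component of $\partial Y$ dominating $S$, by Lemma \ref{spherical}. Near a general point of a component $Z$ of $Y_0$, choose \'etale coordinates $y,x_1,\dots,x_n$ with $z=y^a$. The vector fields from $\fg$ are combinations of the $\partial_{x_i}$, and they span the tangent space of $Z$ by Lemma \ref{dense}. So the sections do not all vanish on $Z$ either. Their linear system thus has no fixed component. Since $\tau$ is a morphism, it has no base point.

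The strata of $\partial Y$ are invariant. By the condition on orbits, $\sigma^*\Theta$ contains none of them. Let $F$ be a general member of our linear system. By Bertini's theorem, $\partial Y+F$ has simple normal crossings, and $\sigma^*\Theta$ contains none of its strata. Hence $(Y,\partial Y+F+\epsilon\sigma^*\Theta)$ is log canonical for small $\epsilon$.

Put $\Delta=\sigma_*(\partial Y+F)-X_0$. Since $K_Y+\partial Y+F\sim0$, we have $K_X+X_0+\Delta\sim0$, and $\sigma$ is crepant. So $(X,X_0+\Delta+\epsilon\Theta)$ is log canonical. By \cite{Ko23} Theorem 2.3, this implies that the fiber over $0$ is semi log canonical. Its log canonical class is that of $\epsilon\Theta$, hence ample. Finally, in such a locally stable projective family, all fibers are Cohen--Macaulay if one is (\cite{KK10}; see also \cite{Ko23} \S2.5). The general fiber is Cohen--Macaulay by Lemma \ref{spherical}.
\end{proof}

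\subsection{Examples}

\begin{example}
Let $S$ be a projective toroidal compactification of $A_g$ with level $\ell\geq3$, over $\bZ[1/\ell]$. It carries a semiabelian scheme $\cA$ \cite{FC90}, which is quasi-projective (\cite{Ra70} Chapter XI). Let $H$ be any smooth affine group scheme over $\bZ$ with connected fibers. For $G=H\times\cA$, Theorem \ref{projective} gives projective moduli spaces over $\bZ[1/\ell]$, in which the abelian variety varies and degenerates together with the pair.

If $H$ is reductive, then in characteristic zero Theorem \ref{slc} applies to every point in the closure of the locus of spherical varieties. For $H=H_1\times H_1$, this locus includes the normal compactifications, equivariant on both sides, of the groups $(H_1\times A)/F$, where $A$ is a fiber of $\cA$ and $F$ is finite and central.
\end{example}

\begin{example}
Let $G=\bG_a$ act on $\bP^1$ by translations, over $k((z))$. Let $D$ be the sum of the points $a_1/z,\dots,a_b/z$, where the $a_i\in k$ are distinct. The stable model is the closure of $\bP^1$ in $(\bP^1)^b$ under $x\mapsto(x-a_i/z)$. Its special fiber consists of the $b$ coordinate lines through $(\infty,\dots,\infty)$. For $b\geq3$ it is not semi log canonical. So Theorem \ref{slc} does not extend to all groups.
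\end{example}

\begin{example}\label{formal}
In characteristic zero, let $G=\bG_a\times\bG_m$ act on $\bP^1$ over $k[\epsilon]/(\epsilon^j)$ by $(a,t)x=t\exp(\epsilon a)x$, and let $D$ be the point $1$. These families of stable pairs are compatible as $j$ varies. They do not come from a family over $k[[\epsilon]]$, since $\bG_a$ has no non-trivial character over a reduced ring of characteristic zero. So the stack of families over all schemes is not algebraic, and the restriction to reduced bases in Theorem \ref{stack} cannot simply be dropped.
\end{example}

\begin{thebibliography}{EHKV01}

\bibitem[Al02]{Al02} V.~Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. \textbf{155} (2002), 611--708.

\bibitem[AB04a]{AB04a} V.~Alexeev and M.~Brion, \emph{Stable reductive varieties I: Affine varieties}, Invent. Math. \textbf{157} (2004), 227--274.

\bibitem[AB04b]{AB04b} V.~Alexeev and M.~Brion, \emph{Stable reductive varieties II: Projective case}, Adv. Math. \textbf{184} (2004), 380--408.

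\bibitem[AB06]{AB06} V.~Alexeev and M.~Brion, \emph{Stable spherical varieties and their moduli}, Int. Math. Res. Pap. (2006).

\bibitem[AK10]{AK10} V.~Alexeev and A.~Knutson, \emph{Complete moduli spaces of branchvarieties}, J. Reine Angew. Math. \textbf{639} (2010), 39--71.

\bibitem[BLR95]{BLR95} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. \textbf{119} (1995), 361--398.

\bibitem[Br07]{Br07} M.~Brion, \emph{Log homogeneous varieties}, Proceedings of the XVIth Latin American Algebra Colloquium, 2007, 1--39.

\bibitem[Br10]{Br10} M.~Brion, \emph{Some basic results on actions of non-affine algebraic groups}, Symmetry and spaces, Progr. Math. \textbf{278}, 2010, 1--20.

\bibitem[Br17]{Br17} M.~Brion, \emph{Some structure theorems for algebraic groups}, Proc. Sympos. Pure Math. \textbf{94}, 2017, 53--126.

\bibitem[EGA4]{EGA4} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES \textbf{28} (1966), \textbf{32} (1967).

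\bibitem[EHKV01]{EHKV} D.~Edidin, B.~Hassett, A.~Kresch and A.~Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

\bibitem[FC90]{FC90} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Gr61]{Gr61} A.~Grothendieck, \emph{Les sch\'emas de Hilbert}, S\'eminaire Bourbaki, expos\'e 221, 1961.

\bibitem[HFJR]{HFJR} D.~Halpern-Leistner, A.~Fernandez Herrero, T.~Jones and R.~Ramkumar, \emph{Projectivity of the moduli of equidimensional branchvarieties}, preprint.

\bibitem[Ke08]{Ke08} D.~Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008), 1327--1336.

\bibitem[KeM97]{KeM97} S.~Keel and S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. \textbf{145} (1997), 193--213.

\bibitem[Kl71]{Kl71} S.~Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, expos\'e XIII, Lecture Notes in Math. \textbf{225}, 1971.

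\bibitem[Ko90]{Ko90} J.~Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. \textbf{32} (1990), 235--268.

\bibitem[Ko07]{Ko07} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem[Ko23]{Ko23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[Ko25]{Ko25} J.~Koll\'ar, \emph{N\'eron models, minimal models, and birational group actions}, arXiv:2502.13800.

\bibitem[KK10]{KK10} J.~Koll\'ar and S.~Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. \textbf{23} (2010), 791--813.

\bibitem[KM83]{KM83} J.~Koll\'ar and T.~Matsusaka, \emph{Riemann--Roch type inequalities}, Amer. J. Math. \textbf{105} (1983), 229--252.

\bibitem[LMB00]{LMB} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[Ra70]{Ra70} M.~Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. \textbf{119}, 1970.

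\bibitem[RG71]{RG71} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[SGA3]{SGA3} M.~Demazure and A.~Grothendieck, \emph{Sch\'emas en groupes II}, Lecture Notes in Math. \textbf{152}, 1970.

\bibitem[Ti11]{Ti11} D.~Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Springer, 2011.

\end{thebibliography}

\end{document}
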